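# The Pinching Constants of Closed Negatively Curved Manifolds Are Dense

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n\ge 4$ and real numbers $1\le a<b$, a closed $n$-manifold $M$ is constructed with the following properties. It has a metric with sectional curvature in $[-b^2,-1]$. Its fundamental group is not the fundamental group of any complete $n$-manifold with sectional curvature in $[-a^2,-1]$. Thus the best pinching constants of closed $n$-manifolds are dense in $[1,\infty)$. The same construction gives hyperbolic groups whose best pinching constant in dimension $n$ is as close as one wishes to $\max\{1,\kappa/(n-2)\}$, for any prescribed $\kappa>0$ and all $n\geq 4$ up to any prescribed bound.

## Introduction

Let $M$ be a closed manifold which admits a metric of negative sectional curvature. Call a metric **$a$-pinched** if $-a^2\le \sec\le -1$. The **pinching constant** $p(M)$ is the infimum of those $a\ge 1$ for which $M$ has an $a$-pinched metric. In dimensions two and three it equals $1$, by uniformization and geometrization. This paper is concerned with the values it takes in higher dimensions.

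Gromov and Thurston [13] proved two theorems on this question in each dimension $n\ge4$. First, there are closed manifolds with $p(M)$ arbitrarily close to $1$ which carry no hyperbolic metric. For these $p(M)>1$; see Belegradek [3]. Second, there are closed manifolds with $p(M)$ arbitrarily large. Their upper and lower estimates do not match, so they do not locate $p(M)$ between these extremes. Closed complex hyperbolic manifolds of complex dimension at least two have $p(M)=2$, by Hernández [14] and Yau and Zheng [24], and Minemyer [17] has constructed Kähler examples with $p(M)$ close to $2$. Other sharp values are known for non-compact spaces. Belegradek and Kapovitch [5] obtained the integers from nilpotent fundamental groups, and Pansu [22] treated quasi-isometry classes of certain homogeneous spaces. For closed manifolds we know of no earlier result placing $p(M)$ near any given number other than $1$ or $2$.

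It will be shown that there are no gaps. For every $n\ge4$ and all $1\le a<b$ there is a closed $b$-pinched $n$-manifold which is not homotopy equivalent to any complete $a$-pinched $n$-manifold (Theorem 6.1). The case $a=1$ recovers the first Gromov–Thurston statement, and letting $a\to\infty$ recovers the second. Since there are only countably many closed manifolds, density cannot be improved to the realization of every value.

The obstruction lies in the fundamental group. For a group $G$ let $p_n(G)$ be the infimum of those $a$ for which $G$ is the fundamental group of a complete $a$-pinched $n$-manifold. Up to normalization this invariant appears in [3, §5]. We also determine, up to an arbitrarily small error, how it depends on $n$ for our groups (Theorem 6.3).

These groups are called books. A book consists of a free group together with many pages, attached $q$ at a time along certain cyclic subgroups. Each page contains a circular chain of $L$ rigid subgroups, which are copies of the group of an excellent tangle. In any $a$-pinched metric a rigid subgroup marks a point, and consecutive marked points are a bounded distance apart. The pages thus give $q$ separated loops of length comparable to $L$ around one closed geodesic. There is room for at most a constant times $L^{(n-2)a}$ such loops. Conversely, if the directions transverse to a loop are made to expand at rate $\lambda$ while the loop itself expands at rate $1$, then there is room for a constant times $L^{(n-2)\lambda}$ pages. The theorems follow because these exponents agree when $\lambda=a$.

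Several of the tools are due to others. The count of loops is a discrete form of the length–area argument by which Pansu [21] bounds conformal dimension in terms of pinching. Rigidity is used through Belegradek's version [3] of the Bestvina–Paulin compactness argument. The slow deformation of warped metrics goes back to [13] and to Farrell and Jones [11]. The attachment of pages is a Klein–Maskit combination; Wang and Zhu [23] use a similar gluing for boundary connected sums. The manifold is closed up by Ontaneda's Riemannian hyperbolization [20], which Nguyen Phan [19] has used for the same purpose.

Section 1 collects facts about group actions and states Ontaneda's theorem. Section 2 counts loops. Section 3 defines books and bounds their pinching from below. Section 4 gives two ways of deforming the metric on an end, and Section 5 uses them to place books in closed manifolds. Section 6 contains the main theorems. The construction of a page is a piece of 3-manifold topology and is left to an appendix.

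## 1. Preliminaries

Manifolds and metrics are smooth. Let $\mathcal H(n,a)$ be the class of complete, simply connected, $a$-pinched $n$-manifolds. An **action** on such a manifold is always isometric, free, and properly discontinuous. The translation length of an isometry $g$ is denoted by $\ell(g)$. If it is positive, then $g$ has an axis. For background see [1] and [9].

In a torsion-free hyperbolic group every virtually nilpotent subgroup is cyclic. Every non-trivial element lies in a unique maximal cyclic subgroup, and this subgroup is malnormal.

**Lemma 1.1.** *Given $n$, $a$, and $D\ge1$, there are positive constants $\eta$, $N$, and $D'$ with the following property. Let a torsion-free hyperbolic group $G$ act on $X\in\mathcal H(n,a)$. Suppose $\alpha,\beta\in G$ do not commute and each moves the point $x$ by at most $D$. Then*

1. *every non-trivial element of $G$ moves $x$ by at least $\eta$;*
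2. *at most $N$ elements of $G$ move $x$ by at most $D$;*
3. *if $\alpha$ and $\beta$ also move $y$ by at most $D$, then $d(x,y)\le D'$.*

*The constants do not depend on $G$, $X$, or the action.*

*Proof.* (1) Let $\mu\le1$ be a Margulis constant for $\mathcal H(n,a)$. By volume comparison the ball $B(x,D+1)$ is covered by at most $J_0=J_0(n,a,D)$ sets of diameter less than $\mu$. Put $J=J_0^2$ and $\eta=\mu/J$.

Suppose $g\ne1$ moves $x$ by less than $\eta$. For $0\le i\le J$ the points $g^i\alpha^{-1}x$ and $g^i\beta^{-1}x$ lie in $B(x,D+1)$. By the pigeonhole principle some $h=g^j$ with $1\le j\le J$ moves each of $x$, $\alpha^{-1}x$, and $\beta^{-1}x$ by less than $\mu$. Thus $h$, $\alpha h\alpha^{-1}$, and $\beta h\beta^{-1}$ all move $x$ by less than $\mu$. By the Margulis lemma they lie in one maximal cyclic subgroup. By malnormality so do $\alpha$ and $\beta$, a contradiction.

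(2) This follows from (1) and volume comparison.

(3) Let $\sigma:[-T,T]\to X$ be the geodesic from $x$ to $y$. By convexity $\alpha$ and $\beta$ move every point of $\sigma$ by at most $D$. Let $g$ be either of them. When $T$ is large, comparison with $\mathbb H^2$ shows that the middle portion of $g\sigma$ is very close to $\sigma$. Hence there is a number $t_g$ with $|t_g|\le 2D$ such that
$$d\big(g\sigma(t),\sigma(t+t_g)\big)\le\theta\qquad\text{for }|t|\le 10D.$$
Here $\theta$ depends only on $D$ and $T$ and tends to $0$ as $T\to\infty$. It follows that $[\alpha,\beta]$ moves $\sigma(0)$ by at most $4\theta$. Applying (1) at $\sigma(0)$ gives $4\theta\ge\eta$, which bounds $T$. ∎

A group is **rigid** if it is torsion-free, hyperbolic, and non-cyclic, and has no non-trivial splitting as an amalgam or HNN extension over a trivial or cyclic subgroup.

**Lemma 1.2.** *Let $S$ be a finite subset of a rigid group $\Lambda$. Given $n$ and $a$, there is a $D$ such that for every action of $\Lambda$ on any $X\in\mathcal H(n,a)$, some point is moved by at most $D$ by every element of $S$.*

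*Proof.* We may assume that $S$ generates $\Lambda$ and contains $1$. Proposition 2.6 of [3] says that if a finitely presented group which is not virtually nilpotent has no such bound, then it splits over a virtually nilpotent subgroup. ∎

Throughout the paper $F$ is a free group of rank two.

**Lemma 1.3.** *Given $n$ and $a$, there is a finite set $\Gamma_0\subset F-\{1\}$ such that for every action of $F$ on any $X\in\mathcal H(n,a)$, some $\gamma\in\Gamma_0$ has $\ell(\gamma)\ge1$.*

*Proof.* The Bochi-type inequality of Breuillard and Fujiwara [8] for Gromov hyperbolic spaces gives a universal constant $D_0\geq1$ with the following property. If $E$ is a finite set of isometries of a CAT$(-1)$ space and every element of $E\cup E^2$ has translation length less than $1$, then some point is moved by at most $D_0$ by every element of $E$.

Let $N$ be the constant of Lemma 1.1 for $D=D_0$. Choose $E\subset F$ with more than $N$ elements, two of which do not commute. By Lemma 1.1(2) there is no such point for $E$. So we may take $\Gamma_0=(E\cup E^2)-\{1\}$. ∎

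We shall need the relative form of Riemannian hyperbolization.

**Theorem 1.4 (Ontaneda).** *Let $Y$ be a closed, connected manifold which bounds a compact manifold. If $\dim Y\ge5$, assume that the Whitehead group of $\pi_1(Y)$ vanishes. Let $h$ be a metric on $Y$, and let $\epsilon>0$. Then there is a compact, connected Riemannian manifold $Z$ with $\partial Z=Y$ and $|\sec+1|<\epsilon$, in which a collar on $\partial Z$ is isometric to*
$$\big([r_*,r_*+1)\times Y,\ dr^2+e^{2r}h\big)$$
*for some real number $r_*$.*

This is established in the proof of Theorem A and its Addendum in [20]. One cones off the boundary of a manifold bounded by $Y$, hyperbolizes, and smooths the metric away from the cone point, near which it has the stated form. Theorem A itself is worded for almost flat $Y$. That hypothesis serves only to make the Whitehead group vanish and to continue the collar to a cusp. For applications of the construction to general $Y$ see [4, Theorem 1.1] and [19].

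## 2. Counting Chains

This section bounds the number of separated loops of a given length which can run around a closed geodesic.

**Proposition 2.1.** *Given $n\ge3$, $a\geq 1$, $D\ge1$, and $N$, there is a constant $C$ with the following property. Let $\gamma$ be an isometry of $X\in\mathcal H(n,a)$ with $\ell(\gamma)\ge1$. Let $q$ and $L$ be positive integers, and let $y_{k,j}$, for $1\le k\le q$ and $j\in\mathbb Z$, be points of $X$. Assume that*

1. $y_{k,j+L}=\gamma y_{k,j}$*;*
2. $d(y_{k,j},y_{k,j+1})\le D$*;*
3. *no ball of radius $D+1$ contains $y_{k,j}$ for more than $N$ pairs $(k,j)$.*

*Then $q\le CL^{(n-2)a}$.*

*Proof.* Let $A$ be the axis of $\gamma$ and let $\pi:X\to A$ be the nearest point projection. Since $\sec\le-1$, we have $\|d\pi\|\le1/\cosh r$ at distance $r$ from $A$. Define $R$ by $\cosh R=2LD$, so that $e^R\le4LD$.

Let $c_k$ be the $\gamma$-invariant broken geodesic through the points $y_{k,j}$. Call one of its segments **shallow** if it comes within $R$ of $A$, and **deep** otherwise. The $L$ segments in one period of $c_k$ project onto the whole circle $A/\langle\gamma\rangle$, which has length $\ell(\gamma)\ge1$. The projections of the deep ones have total length at most $LD/\cosh R=1/2$. So the projections of the shallow ones cover at least half of the circle.

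By averaging over the circle, there is a point $z\in A$ such that $H=\pi^{-1}(z)$ meets a shallow segment of $c_k$ for at least $q/2$ values of $k$. For each such $k$ choose a point $w_k$ of this intersection. Then
$$d(w_k,z)=d(w_k,A)\le R+D.$$

Now $H$ is the image under $\exp_z$ of the hyperplane normal to $A$. Since $\sec\ge-a^2$, the Rauch comparison theorem shows that $H\cap B(z,R+D)$ is a $1$-Lipschitz image of a ball of radius $R+D$ in the simply connected $(n-1)$-manifold of constant curvature $-a^2$. It is therefore covered by at most $C_1e^{(n-2)a(R+D)}$ unit balls of $X$, where $C_1=C_1(n,a)$.

Each $w_k$ is within $D$ of some $y_{k,j}$. By (3), each of these unit balls contains $w_k$ for at most $N$ values of $k$. Hence
$$q\le 2NC_1\,(4De^{D})^{(n-2)a}\,L^{(n-2)a}.\qquad∎$$

## 3. Books

A **page** consists of a torsion-free hyperbolic group $P$, a homomorphism $\varphi:P\to\mathbb Z$, an element $\tau$ with $\varphi(\tau)=1$, and a subgroup $\Lambda\subseteq\ker\varphi$, subject to the following conditions.

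- (P1) $\Lambda$ is rigid.
- (P2) $\Lambda\cap\tau\Lambda\tau^{-1}$ contains two elements $\alpha$ and $\beta$ which do not commute.
- (P3) $P$ is a geometrically finite group of orientation preserving isometries of $\mathbb H^3$ with non-empty domain of discontinuity. Its parabolic elements are exactly the conjugates of the non-zero powers of $\tau$.

**Proposition 3.1.** *Pages exist.*

The proof is in the Appendix. Fix one page for the rest of the paper. For $L\ge1$ let $P_L=\varphi^{-1}(L\mathbb Z)$. This subgroup contains $\tau^L$ and all the groups $\tau^j\Lambda\tau^{-j}$. Since $\varphi(\tau)=1$, the subgroups $\langle\tau\rangle$ of $P$ and $\langle\tau^L\rangle$ of $P_L$ are maximal cyclic.

Let $\Gamma$ be a finite subset of $F-\{1\}$. The **book** $B(\Gamma,q,L)$ is obtained from $F$ as follows. For each $\gamma\in\Gamma$ take $q$ copies of $P_L$, and amalgamate each of them with $F$ by identifying its element $\tau^L$ with $\gamma$. At each stage the amalgamated cyclic subgroup is malnormal in the new factor. Hence $B(\Gamma,q,L)$ is torsion-free and hyperbolic [6, 16]. Two distinct copies of $P_L$ meet only within their subgroups $\langle\tau^L\rangle$.

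**Theorem 3.2.** *Given $n\ge3$ and $a\ge1$, there are a finite set $\Gamma_0\subset F-\{1\}$ and a constant $C$ with the following property. If $\Gamma\supseteq\Gamma_0$ and $B(\Gamma,q,L)$ acts on some $X\in\mathcal H(n,a)$, then $q\le CL^{(n-2)a}$.*

*Proof.* Take $\Gamma_0$ from Lemma 1.3. Given the action, choose $\gamma\in\Gamma_0$ with $\ell(\gamma)\ge1$. Number the copies of $P_L$ attached along $\gamma$ by $k=1,\dots,q$. For $j\in\mathbb Z$ let $\iota_{k,j}$ be the embedding $g\mapsto\tau^jg\tau^{-j}$ of $\Lambda$ in the $k$th copy. Then
$$\iota_{k,j+L}(g)=\gamma\,\iota_{k,j}(g)\,\gamma^{-1}.$$

Let $S=\{\alpha,\beta,\tau^{-1}\alpha\tau,\tau^{-1}\beta\tau\}$. By (P2) this is a subset of $\Lambda$. Let $D\ge1$ be given by Lemma 1.2. For $0\le j<L$ choose a point $y_{k,j}$ which is moved by at most $D$ by every element of $\iota_{k,j}(S)$. Extend to all $j$ by setting $y_{k,j+L}=\gamma y_{k,j}$. The displacement bound then holds for all $j$.

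The non-commuting elements $\iota_{k,j}(\alpha)$ and $\iota_{k,j}(\beta)$ belong to both $\iota_{k,j}(S)$ and $\iota_{k,j+1}(S)$. So Lemma 1.1(3) gives $d(y_{k,j},y_{k,j+1})\le D'$. We may assume $D'\ge1$.

We claim that the elements $\iota_{k,j}(\alpha)$ are all distinct. They are non-trivial and are killed by $\varphi$, so none lies in $\langle\tau^L\rangle$. This distinguishes different values of $k$. If two with the same $k$ agreed, then $\alpha$ would commute with a non-zero power of $\tau$. It would then lie in $\langle\tau\rangle\cap\ker\varphi=\{1\}$. This proves the claim.

Suppose a ball of radius $D'+1$ contains $y_{k_0,j_0}$. Whenever it also contains $y_{k,j}$, the element $\iota_{k,j}(\alpha)$ moves $y_{k_0,j_0}$ by at most $D+4(D'+1)$. By the claim and Lemma 1.1(2), the number of such pairs $(k,j)$ is bounded.

None of these bounds depends on $\Gamma$, $q$, $L$, or the action. Now apply Proposition 2.1. ∎

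## 4. Deforming Ends

Let $W$ be the interior of a compact manifold $\overline W$ with boundary $Y$. A metric $g$ on $W$ is **asymptotically hyperbolic** if, for a defining function $x$ of $Y$, the metric $x^2g$ extends smoothly to a metric on $\overline W$ in which $|dx|=1$ along $Y$. The condition does not depend on $x$ and can be checked locally along $Y$. Such a metric is complete. Convex cocompact hyperbolic manifolds are examples, as are manifolds with end $dr^2+e^{2r}h$.

Both lemmas below use the fact that sectional curvature depends continuously on the 2-jet of the metric. The first is the warping deformation of [11], adapted to this setting.

**Lemma 4.1.** *Let $W$ have an asymptotically hyperbolic metric whose curvature lies in an open interval $I$ containing $-1$. Let $h$ be any metric on $Y$. Then $W$ has a metric with curvature in $I$ which equals $dr^2+e^{2r}h$ on a neighborhood $[r_0,\infty)\times Y$ of infinity.*

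*Proof.* By Graham and Lee [12, §5], near infinity the given metric has the form $dr^2+e^{2r}h_{e^{-r}}$, where $h_x$ is a family of metrics on $Y$ which is smooth up to $x=0$. Let $\chi(r)$ increase from $0$ to $1$ on $[r_1,r_1+T]$, with $\chi'$ and $\chi''$ of size $O(1/T)$. Replace $h_{e^{-r}}$ by
$$k=(1-\chi(r))\,h_{e^{-r}}+\chi(r)\,h .$$

Work in a fixed finite atlas on $Y$, with $r\ge r_1$. The matrix $k(r,y)$ stays in a compact set of positive definite matrices. Its derivatives of order at most two are bounded, and $\partial_rk$ and $\partial_r^2k$ are $O(1/T+e^{-r_1})$.

Near a point $(\bar r,\bar y)$ use the coordinates $\hat r=r-\bar r$ and $\hat y=e^{\bar r}(y-\bar y)$. In these coordinates the 2-jet of $dr^2+e^{2r}k$ at the origin differs by $O(1/T+e^{-r_1})$ from that of $d\hat r^2+e^{2\hat r}k(\bar r,\bar y)$. The latter metric has constant curvature $-1$. So it suffices to take $r_1$ and $T$ large. ∎

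Let $U=(\mathbb R/\mathbb Z)\times\{x\in\mathbb R^{n-2}:|x|\le2\}$, with coordinates $(z,x)$. Fix a smooth function $\psi(x)$ with values in $[0,1]$ which equals $1$ for $|x|\le1$ and vanishes near $|x|=2$.

**Lemma 4.2.** *Let $\lambda>1$, and let $I$ be an open interval containing $[-\lambda^2,-1]$. There are positive constants $\delta$ and $r_1$ with the following property. If $s(r)$ is a smooth function with $s=0$ for $r\le r_1$, $0\le s'\le\lambda-1$, and $|s''|\le\delta$, then the metric*
$$dr^2+e^{2r}dz^2+e^{2r+2s(r)\psi(x)}|dx|^2$$
*on $\mathbb R\times U$ has curvature in $I$.*

*Proof.* For $1\le\nu\le\lambda$ consider the model metric
$$g_\nu=dr^2+e^{2r}dz^2+e^{2\nu r}|dx|^2 .$$
Its curvature operator is diagonal on the coordinate planes, with eigenvalues among $-1$, $-\nu$, and $-\nu^2$. So its sectional curvatures lie in $[-\lambda^2,-1]$.

The given metric is hyperbolic for $r\le r_1$. Consider a point $(\bar r,\bar z,\bar x)$ with $\bar r\ge r_1$. Put $f=r+s(r)\psi(x)$, and let $\bar f\ge\bar r$ be its value at this point. In the coordinates
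$$\hat r=r-\bar r,\qquad \hat z=e^{\bar r}(z-\bar z),\qquad \hat x=e^{\bar f}(x-\bar x)$$
the metric is $d\hat r^2+e^{2\hat r}d\hat z^2+e^{2(f-\bar f)}|d\hat x|^2$.

At the origin $\partial_{\hat r}f=1+s'\psi$ is a number $\nu\in[1,\lambda]$, and $|\partial_{\hat r}^2f|\le\delta$. Since $0\le s(\bar r)\le(\lambda-1)\bar r$, every first or second derivative of $f$ involving $\hat x$ is $O((1+\bar r)e^{-\bar r})$. So for small $\delta$ and large $r_1$ the 2-jet is as close as we wish to that of $g_\nu$. The model jets form a compact family, and the lemma follows. ∎

Note that $\delta$ and $r_1$ do not depend on the total growth of $s$.

## 5. Attaching Pages

**Theorem 5.1.** *Let $n\ge4$ and $1<\lambda<b$, and let $\Gamma\subset F-\{1\}$ be finite. There is a $c>0$ such that for all sufficiently large $L$ and all $q\le cL^{(n-2)\lambda}$, the book $B(\Gamma,q,L)$ is a subgroup of the fundamental group of a closed $b$-pinched $n$-manifold.*

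*Proof.* Choose an open interval $I=(-b_2^2,-b_1^2)$ with $0<b_1<1<\lambda<b_2$ and $b_2/b_1\le b$. After rescaling, a metric with curvature in $I$ is $b$-pinched. So it suffices to keep the curvature in $I$.

*Step 1. The base.* Realize $F$ as an orientation preserving Schottky group in $\mathbb H^n$, and let $W_0=\mathbb H^n/F$. Its boundary at infinity $Y_0$ is a connected sum of two copies of $S^1\times S^{n-2}$, with fundamental group $F$.

Since $Y_0$ is orientable and has dimension at least three, the elements $\gamma\in\Gamma$ are represented by disjoint embedded loops with trivial normal bundles. Let $U_\gamma$ be disjoint tubular neighborhoods of these loops, each identified with $U$. Choose a metric $h$ on $Y_0$ which equals $dz^2+|dx|^2$ on each $U_\gamma$. By Lemma 4.1 we may give $W_0$ a metric with curvature in $I$ which is $dr^2+e^{2r}h$ for $r\ge r_0$.

*Step 2. The cusp of the page.* Write $\mathbb H^n$ as the set of points $(z,u,t)\in\mathbb R\times\mathbb R^{n-2}\times(0,\infty)$, with metric $t^{-2}(dz^2+|du|^2+dt^2)$. Extend the action of $P$ from $\mathbb H^3$ to $\mathbb H^n$, normalized so that $\tau(z,u,t)=(z+1,u,t)$. It is still geometrically finite. Let $\Omega\subset S^{n-1}$ be its domain of discontinuity.

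By [7] there is a $\rho>0$ with the following properties. The region
$$V(\rho)=\{(z,u,t):t\ge0,\ |u|^2+t^2\ge\rho^2\}$$
lies in $\mathbb H^n\cup\Omega$. It is disjoint from its translates by elements of $P-\langle\tau\rangle$. The complement in $(\mathbb H^n\cup\Omega)/P$ of the image of the interior of $V(2\rho)$ is compact.

Let $E_L$ be the preimage of this compact set in the $L$-fold cover $(\mathbb H^n\cup\Omega)/P_L$. Since $\varphi(\tau)=1$, it is obtained from the cover by removing the interior of the single piece $V(2\rho)/\langle\tau^L\rangle$. This piece is a collar, so $\pi_1(E_L)=P_L$. A neighborhood of the frontier of $E_L$ is the shell
$$\rho^2\le|u|^2+t^2\le4\rho^2,\qquad z\in\mathbb R/L\mathbb Z .$$

*Step 3. Stretching.* Take $\delta$ and $r_1\ge r_0$ as in Lemma 4.2. Fix a smooth non-decreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[T,\infty)$, with $(\lambda-1)\chi'\le\delta$. For large $L$ define $R>0$ and $r_2$ by
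$$r_2=r_1+T+R=\log(L/3\rho).$$
Thus $e^R$ is a constant multiple of $L$. Let $s$ vanish for $r\le r_1$ and satisfy
$$s'(r)=(\lambda-1)\big(\chi(r-r_1)-\chi(r-r_1-R)\big).$$
Then $s$ satisfies the hypotheses of Lemma 4.2, and $s=(\lambda-1)R$ for $r\ge r_2$.

Over each $U_\gamma$ replace the metric of $W_0$ by that of Lemma 4.2. The new metric is smooth, is asymptotically hyperbolic, and has curvature in $I$.

Consider the part of the end over $U_\gamma$ where $r\ge r_2$ and $|x|\le1$. Replace $z$ by $Lz$, and put
$$u=Le^{(\lambda-1)R}x,\qquad t=Le^{-r}.$$
In these coordinates the metric is $t^{-2}(dz^2+|du|^2+dt^2)$, and the region is
$$z\in\mathbb R/L\mathbb Z,\qquad |u|\le c_1L^{\lambda},\qquad 0<t\le3\rho ,$$
where $c_1>0$ does not depend on $L$.

*Step 4. Attaching the pages.* There is a $c>0$ such that for large $L$ the ball $|u|<c_1L^\lambda$ in $\mathbb R^{n-2}$ contains at least $cL^{(n-2)\lambda}$ disjoint closed balls of radius $3\rho$. Let $u_1,\dots,u_q$ be the centers of $q$ of them.

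For each $\gamma$ and each $k$, remove from the compactification of $W_0$ the half-tube $|u-u_k|^2+t^2<4\rho^2$. Attach a copy of $E_L$ in its place by the map $(z,u,t)\mapsto(z,u+u_k,t)$ on the frontier. On both sides of the seam the metric is $t^{-2}(dz^2+|du|^2+dt^2)$. We therefore obtain a compact manifold $\overline W$ whose interior $W$ has a smooth, asymptotically hyperbolic metric with curvature in $I$.

Removing the half-tubes does not change the homotopy type of the base. Each seam is the product of a circle and a disk. The circle represents $\gamma$ on one side and $\tau^L$ on the other. By van Kampen's theorem $\pi_1(W)=B(\Gamma,q,L)$.

*Step 5. The boundary.* The manifold $Y=\partial\overline W$ is obtained from $Y_0$ by removing tubular neighborhoods of circles and attaching copies of $\Omega/P_L$, each with a collar on its end removed. The limit set of $P$ is a proper closed subset of a round 2-sphere in $S^{n-1}$. So $\Omega$ is connected, and hence $Y$ is connected.

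Suppose $n\ge6$. This 2-sphere then has codimension at least three, so $\Omega$ is simply connected by general position. Thus $\pi_1(\Omega/P_L)=P_L$. Removing circles from $Y_0$ does not change its fundamental group, and the pieces are glued along copies of $S^1\times S^{n-3}$. So $\pi_1(Y)$ is also $B(\Gamma,q,L)$. This group is torsion-free and hyperbolic, so its Whitehead group vanishes [2]. Hence Theorem 1.4 applies to $Y$ for every $n\ge4$.

*Step 6. Closing up.* Choose a metric $h'$ on $Y$ which is not flat. By Lemma 4.1 we may assume that the metric of $W$ is $dr^2+e^{2r}h'$ for $r\ge r_3$. Apply Theorem 1.4 to $(Y,h')$ with $\epsilon$ so small that $(-1-\epsilon,-1+\epsilon)\subseteq I$.

In the collar of $Z$ the planes tangent to $Y$ have curvature $-1+e^{-2r}\sec_{h'}$. Since $h'$ is not flat, we have $r_*>r_3$ once $\epsilon$ is small enough. Let $W_*$ be the compact part of $W$ bounded by $\{r_*\}\times Y$, and let $M=W_*\cup_YZ$.

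The metric has the form $dr^2+e^{2r}h'$ on both sides of $Y$. So $M$ is a closed Riemannian manifold with curvature in $I$. The boundary of $W_*$ is convex, and so $\pi_1(W_*)\to\pi_1(M)$ is injective [9, II.4.14]. Since $\pi_1(W_*)=B(\Gamma,q,L)$, we are done. ∎

## 6. Pinching Constants

**Theorem 6.1.** *Let $n\ge4$ and $1\le a<b$. There is a closed $n$-manifold $M$ with the following properties.*

1. *$M$ has a metric with $-b^2\le\sec\le-1$.*
2. *No complete $n$-manifold with $-a^2\le\sec\le-1$ has fundamental group isomorphic to $\pi_1(M)$.*

*In particular $a\le p_n(\pi_1M)\le p(M)\le b$.*

*Proof.* Choose $\lambda$ with $a<\lambda<b$. Let $\Gamma_0$ and $C$ be given by Theorem 3.2 for $n$ and $a$. Let $c$ be given by Theorem 5.1 for $\Gamma=\Gamma_0$. Put $q=\lfloor cL^{(n-2)\lambda}\rfloor$. Since $\lambda>a$, we can take $L$ so large that Theorem 5.1 applies and $q>CL^{(n-2)a}$.

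We obtain a closed $b$-pinched manifold $M$ whose fundamental group contains $B(\Gamma_0,q,L)$. If (2) failed, then $\pi_1(M)$, and hence this book, would act on a member of $\mathcal H(n,a)$. This contradicts Theorem 3.2. ∎

**Corollary 6.2.** *For each $n\ge4$ the pinching constants of closed negatively curved $n$-manifolds form a dense subset of $[1,\infty)$.* ∎

The definition of a book does not involve the dimension. So one can also compare different dimensions.

**Theorem 6.3.** *Let $\kappa>0$, $\epsilon>0$, and $m\ge4$. There is a torsion-free hyperbolic group $G$ such that*
$$\Big|\,p_n(G)-\max\Big\{1,\frac{\kappa}{n-2}\Big\}\Big|\le\epsilon\qquad\text{for }4\le n\le m .$$

*Proof.* Put $\lambda_n=\max\{1,\kappa/(n-2)\}$. For each $n$ in the given range with $\lambda_n-\epsilon\ge1$, take the finite set given by Theorem 3.2 for $a=\lambda_n-\epsilon$. Let $\Gamma$ be a finite subset of $F-\{1\}$ containing all of these sets. Let $G=B(\Gamma,\lfloor L^\kappa\rfloor,L)$ with $L$ large.

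For every $n$ in the range we have $\kappa<(n-2)(\lambda_n+\epsilon/2)$. So Theorem 5.1, with $\lambda=\lambda_n+\epsilon/2$ and $b=\lambda_n+\epsilon$, gives $p_n(G)\le\lambda_n+\epsilon$.

If $\lambda_n-\epsilon\ge1$, then $\kappa>(n-2)(\lambda_n-\epsilon)$, and Theorem 3.2 gives $p_n(G)\ge\lambda_n-\epsilon$. Otherwise this inequality is trivial. ∎

## Appendix: The Existence of Pages

A tangle in a 3-ball is **excellent** if its exterior is irreducible and $\partial$-irreducible and every incompressible annulus or torus properly embedded in the exterior is $\partial$-parallel. Myers [18, Proposition 4.1] constructed excellent tangles with any number of components greater than one. We obtain a page by gluing the exterior of such a tangle to itself.

We use Thurston's hyperbolization theorem in the following form [15, Theorem 1.43]. Let $Q$ be a compact, orientable, irreducible 3-manifold with non-empty boundary, whose fundamental group is non-abelian and contains no $\mathbb Z^2$. Let $A\subset\partial Q$ be empty or an incompressible annulus. Suppose every $\pi_1$-injective map of an annulus into $Q$ with boundary in $A$ is homotopic, as a map of pairs, into $A$. Then the interior of $Q$ has a geometrically finite hyperbolic structure whose parabolic elements are exactly the non-trivial elements conjugate into $\pi_1(A)$. Taking $A=\emptyset$ shows that $\pi_1(Q)$ is torsion-free and hyperbolic.

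*Proof of Proposition 3.1.* Let $Q_0$ be the exterior of an excellent tangle with three components. Its boundary is a connected surface of genus three, and so it contains no incompressible torus. By the torus theorem and hyperbolization, $\Lambda=\pi_1(Q_0)$ is a non-cyclic, torsion-free hyperbolic group.

A non-trivial splitting of $\Lambda$ over a trivial or cyclic subgroup would give an essential sphere, disk, or annulus in $Q_0$ [10, Proposition 2.3.1]. There is none, and so (P1) holds.

Choose disjoint once-holed tori $\Sigma_0$ and $\Sigma_1$ in $\partial Q_0$. Their complement is a twice-holed torus. Identify $\Sigma_0$ with $\Sigma_1$ so as to obtain an orientable manifold $Q$, and let $\Sigma$ be their common image. Then $\Sigma$ is incompressible, $Q$ is irreducible, and $\partial Q$ is a connected surface of genus two.

We claim that $Q$ contains no incompressible torus. Suppose $T$ is one, isotoped to meet $\Sigma$ in as few curves as possible. These curves are essential in both surfaces. There is at least one, since $Q_0$ contains no incompressible torus. So $\Sigma$ cuts $T$ into incompressible annuli in $Q_0$.

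Any one of these is parallel to an annulus $A'$ in $\partial Q_0$ whose boundary lies in $\Sigma_0\cup\Sigma_1$. No essential curve of $\Sigma_0$ is isotopic in $\partial Q_0$ to a curve of $\Sigma_1$. It follows that $A'$ lies in a single $\Sigma_i$. Pushing across the parallelism and through $\Sigma$ reduces the number of curves. This contradiction proves the claim.

By the torus theorem $P=\pi_1(Q)$ contains no $\mathbb Z^2$. Hence it is torsion-free and hyperbolic.

Let $\varphi:P\to\mathbb Z$ be given by intersection number with $\Sigma$. The curve $\partial\Sigma$ does not separate $\partial Q$, so there is a simple closed curve $\omega$ in $\partial Q$ which crosses it once. Put the base point on $\omega-\Sigma$, and let $\tau$ be the class of $\omega$, oriented so that $\varphi(\tau)=1$.

Then $\Lambda\subseteq\ker\varphi$, and $P$ is an HNN extension of $\Lambda$ over $\pi_1(\Sigma)$ with stable letter $\tau$. Thus $\Lambda\cap\tau\Lambda\tau^{-1}$ is a conjugate of $\pi_1(\Sigma)$, which is free of rank two. This proves (P2).

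Finally, let $A$ be an annular neighborhood of $\omega$ in $\partial Q$. Since $\varphi(\tau)=1$, the subgroup $\langle\tau\rangle$ is maximal cyclic, and hence malnormal. A $\pi_1$-injective map of an annulus into $Q$ with boundary in $A$ gives an element of $P$ conjugating one non-zero power of $\tau$ to another. This element must lie in $\langle\tau\rangle$. Since $Q$ is aspherical, the map is then homotopic into $A$.

So hyperbolization applies to $(Q,A)$. The domain of discontinuity is non-empty because $\partial Q-A$ is non-empty. This proves (P3). ∎
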